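\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\Cp}{\mathbb C_p}\newcommand{\PP}{\mathbb P}\newcommand{\bC}{\mathbf C}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}\newcommand{\cX}{\mathcal X}
\newcommand{\Kab}{K^{\mathrm{ab}}}\newcommand{\Kb}{\overline K}
\newcommand{\ab}{\mathrm{ab}}\newcommand{\an}{\mathrm{an}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Tr}{Tr}
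\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Pic}{Pic}

\title[Small points over maximal abelian extensions]
{Small points over maximal abelian extensions in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field. We prove that $\Kab$ has the Bogomolov property for the
canonical height of every polarized endomorphism of a projective variety, and more
generally for the height of every nef adelic line bundle with ample underlying bundle.
We also prove that a polarized endomorphism of a normal variety has Zariski dense
preperiodic points over the maximal abelian extension of some number field if and only
if it is exceptional with complex multiplication. This answers two questions of Looper
in all dimensions, one of them up to finite extension of $K$. The main step removes
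unbounded wild ramification from a sequence of small points, by means of an action of a
formal torus that is constructed from the height alone.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a geometrically integral projective variety over a number field $K$. An
endomorphism $f$ of $X$ is \emph{polarized} if $f^*L\simeq L^{\otimes d_f}$ with $L$ ample
and $d_f\ge2$. Its canonical height $\hat h_f$ vanishes exactly at the preperiodic points.
Looper \cite[Questions 1.3 and 1.4]{Lo} asked, for $X=\PP^N$:
\begin{enumerate}
\item[(Q1)] For which $f$ does $X(\Kab)$ contain only finitely many preperiodic points?
\item[(Q2)] For which $f$ are the positive values of $\hat h_f$ on $X(\Kab)$ bounded away
from $0$?
\end{enumerate}

\subsection*{Previous results}
The gap in (Q2) was proved for the Weil height by Amoroso--Dvornicich \cite{AD} and
Amoroso--Zannier \cite{AZ}, and for abelian varieties by Baker--Silverman \cite{BS}. Zarhin
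\cite{Za} answered (Q1) for abelian varieties. Over the cyclotomic closure,
Dvornicich--Zannier \cite{DZ} treated preperiodic points of polynomials, and
Ji--Xie--Zhang \cite{JXZ} those of regular polynomial endomorphisms of affine space.
Looper \cite{Lo} treated both questions for polynomials with a finite superattracting
cycle and a place of bad reduction. The strongest results are recent.
\begin{itemize}
\item Ferraguti and Pagano \cite{FP} settled both questions for $X=\PP^1$, the first up
to finite extension of $K$. They use the classification of invariant curves in
$\PP^1\times\PP^1$.
\item Ji, Song and Xie \cite{JSX} classified virtually abelian backward orbits in every
dimension. They also proved a rigidity theorem for generic sequences of small abelian
points \cite[Theorem 1.10]{JSX}, \emph{assuming that the ramification of the sequence is
bounded at almost every prime}.
\item G.-R. Zhang \cite{GZ} proved a gap and finiteness theorem for the critical height on
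the moduli space of polynomials. He excludes wild ramification by means of a finiteness
theorem for intertwined polynomials.
\end{itemize}
In general, unbounded wild ramification does occur, as roots of unity show.

\subsection*{New results}
We use adelic line bundles in the sense of \cite{Zh,YZ}. If $\overline L$ is nef, then
$h_{\overline L}\ge0$. Canonical heights of polarized endomorphisms are of this form.

\begin{main}\label{A}
Let $\overline L$ be a nef adelic line bundle on $X$ with $L$ ample. There is $\eps>0$
such that every $P\in X(\Kab)$ satisfies $h_{\overline L}(P)=0$ or
$h_{\overline L}(P)\ge\eps$.

Moreover, let $f$ be a polarized endomorphism of $X$ and $D\ge1$. There is $\eps>0$ such
that $\hat h_f(P)\ge\eps$ for every non-preperiodic $P\in X(\Kb)$ with
$[\Kab(P):\Kab]\le D$.
\end{main}

So the answer to (Q2) is: \emph{for all $f$}. The constant is not effective.

Following \cite[Definition 1.4]{JSX}, a polarized endomorphism $f$ of a normal $X$ is
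\emph{exceptional} if over $\Kb$ there are
\begin{itemize}
\item a torsor $G\to A$ under a torus, over an abelian variety $A$ (possibly a point);
\item a self-isogeny $f_G$ of $G$ inducing, for some $m\geq2$, an $m$-polarized isogeny of
$A$ and the $m$-th power map of the torus;
\item a morphism $\Pi:G\to X$, finite onto a dense open set, with
$\Pi\circ f_G=f^l\circ\Pi$ for some $l\ge1$.
\end{itemize}
It is \emph{exceptional with CM} if $A$ can be chosen with complex multiplication.
A sequence is \emph{generic} in a variety if each proper closed subset contains only
finitely many terms. It is \emph{small} if its heights tend to $0$.

\begin{main}\label{B}
Let $f$ be a polarized endomorphism of a normal $X$ with $\dim X\ge1$. The following are
equivalent.
\begin{enumerate}
\item For some finite $K'/K$, the set $X(K'^{\ab})$ contains a generic small sequence.
\item For some finite $K'/K$, the preperiodic points in $X(K'^{\ab})$ are Zariski dense.
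\item $f$ is exceptional with CM.
\end{enumerate}
\end{main}

\begin{maincor}\label{C}
For a polarized endomorphism $f$ of $X$, the following are equivalent.
\begin{enumerate}
\item For every finite $K'/K$, the set $X(K'^{\ab})$ contains only finitely many
preperiodic points.
\item For every finite $K'/K$ there is $\eps>0$ such that
$\{P\in X(K'^{\ab}):\hat h_f(P)<\eps\}$ is finite.
\item There is no positive-dimensional subvariety $Z\subset X_{\Kb}$ with $f^k(Z)=Z$,
$k\ge1$, such that $f^k$ induces an exceptional map with CM on the normalization of $Z$.
\end{enumerate}
\end{maincor}

This answers (Q1) up to finite extension of $K$. Such an extension is unavoidable in a
geometric criterion, as CM elliptic curves over $\Q$ show. Our last result removes the
ramification hypothesis from \cite[Theorem 1.10]{JSX}, and identifies the height exactly.

\begin{main}\label{D}
Let $X$ be normal with $\dim X\ge1$, and let $\overline L$ be nef with $L$ ample. Suppose
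that $X(\Kab)$ contains a generic small sequence. Then there are a finite surjective
morphism $\pi:X\to Y$ onto a normal projective variety, and an endomorphism $g$ of $Y$,
polarized by an ample $\Q$-line bundle and exceptional with CM, such that
$h_{\overline L}=\hat h_g\circ\pi$.
\end{main}

\subsection*{Method}
Let $(P_i)$ be a generic small sequence of abelian points. If its ramification at a prime
above $p$ is bounded, non-archimedean equidistribution forces the pairs
$(P_i,\mathrm{Frob}\,P_i)$ onto a correspondence that lifts Frobenius. This idea, and the
quotient construction of \S\ref{s:class}, appear in \cite{JSX}; see also \cite{XY,FP,GZ}.
By the arithmetic Hodge index theorem such a correspondence multiplies heights by $p$.
Galois conjugation preserves heights, so $h(P_i)=0$.

For $\mathbb G_m$, Amoroso and Dvornicich reduce wild ramification by multiplying by a root
of unity. We construct a substitute for this operation on an arbitrary variety. In
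\S\S\ref{s:rigid}--\ref{s:frames} we show that the height-preserving correspondences which
fit into $p$-adic analytic families indexed by $\mu_{p^\infty}$ form a group
$(\Q_p/\Z_p)^r$ with $r\le\dim X$. It is not required to act on $X$ or on a finite cover. In
\S\ref{s:descent} we show, using Sen's theorem, that this group accounts for all but a
bounded part of the wild ramification of the $P_i$. In \S\ref{s:frob} we obtain the lift of
Frobenius with no hypothesis on ramification.

Theorem \ref{A} uses only published results, which are stated where they are needed.
The preprint \cite{JSX} is used only in \S\ref{s:class}, for the other three statements.

\section{Correspondences from small points}\label{s:corr}

\subsection*{Setting}
Heights are absolute. Since $\Kab\subset K'^{\ab}$, we may enlarge $K$ when convenient. In
\S\S\ref{s:corr}--\ref{s:frob} we fix $X$ of dimension $n\ge1$, a nef $\overline L$ with $L$
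ample, and \emph{a generic small sequence $(P_i)$ in $X(\Kab)$}. Write $h=h_{\overline L}$.
We may assume that the $P_i$ are smooth points of $X$. Replacing $\overline L$ by a multiple,
we assume $X\subset\PP^N$ and $L=\cO(1)$. On $X^s$ we use the sum of the heights.
Subvarieties are closed and $K$-irreducible unless stated otherwise. By noetherianity,
every sequence has a subsequence which is generic in some subvariety.

A prime $\mathfrak p$ of $K$ is \emph{good} if $K_{\mathfrak p}=\Q_p$ with $p>n+1$, the metric
of $\overline L$ at $\mathfrak p$ is the standard metric of $\cO(1)$, and the closure
$\cX\subset\PP^N_{\Z_p}$ of $X$ has geometrically integral special fibre. All but finitely
many primes of degree one are good. We fix a good prime, so that $K\subset\Q_p\subset\Cp$.

A \emph{unit chart} of $\PP^N$ over a valued field is a set
$\{x_l=1,\ \max_k|x_k|\le1\}$. For points with coordinates of norm $1$, put
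$d(a,b)=\max|a_kb_l-a_lb_k|$. In a common unit chart this is the sup distance. For
$q\in\{1,p\}$, let $\Fr_q$ raise the coordinates to the $q$-th power. It does not increase $d$.

Let $\cE$ be the set of $K$-embeddings $w:\Kb\to\overline\Q_p$, with its invariant
probability measure. Write $a^w$ for the image of a $\Kb$-point $a$. A condition depending
on $i$ holds \emph{for most $w$} if it holds on a set whose measure tends to $1$ as
$i\to\infty$.

For a subvariety $V\subset X^s$, let $V^{\an}$ be the Berkovich space of $V_{\Cp}$. Let
$\Sigma(V)\subset V^{\an}$ be the finite set of points that reduce to generic points of the
special fibre of the closure of $V$ in $(\PP^N)^s$ over $\cO_{\Cp}$. We use three known facts.

\smallskip\noindent
\textbf{(E) Equidistribution} \cite[Theorem 3.1]{Yu}, \cite{CL}. \emph{If $(a_i)$ is generic
and small in $V$, the distributions of $a_i^w$ converge weakly to a probability measure with
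support $\Sigma(V)$.} Indeed, $V$ has height $0$ by Zhang's inequality \cite{Zh}, and the
metric at $\mathfrak p$ comes from an ample model. If $V$ is not geometrically irreducible, one
applies the theorem to a geometric component, at all places above $\mathfrak p$ of its field of
definition. In particular, a closed set containing $a_i^w$ for most $w$ contains $\Sigma(V)$.

\smallskip\noindent
\textbf{(M) Maximum principle} \cite[\S2.4]{Be}. \emph{On the intersection of $V^{\an}$ with a
product of unit charts, if nonempty, the absolute value of a polynomial over $\Cp$ in the
affine coordinates attains its maximum at a point of $\Sigma(V)$.}

\smallskip\noindent
\textbf{(H) Hodge index theorem} \cite[Theorem 1.3]{YZ}. \emph{On a normal projective variety
of dimension $n$ over $\overline\Q$, let $\overline H'$ be the sum of a nef adelic line bundle
with ample underlying bundle $H$ and of a bundle of positive degree pulled back from the base.
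Let $\overline M$ be integrable, with $m\overline H'\pm\overline M$ nef for some $m$. If
$M\cdot H^{n-1}=0$ and $\overline M^2\cdot(\overline H')^{n-1}=0$, then $\overline M$ is pulled
back from the base, as an adelic $\Q$-line bundle.}

\begin{defn}
Let $q\in\{1,p\}$ and $0\le\eps<1$. A \emph{$(q,\eps)$-correspondence} is a subvariety
$W\subset X\times X$ that dominates the first factor and satisfies
\[
d(\Fr_qa,b)\le\eps\ \text{ on }W(\Cp),\qquad h(b)=q\,h(a)\ \text{ on }W(\Kb).
\]
\end{defn}

The first condition implies that each fibre of either projection lies in one residue class.
Such a fibre is affine and projective, hence finite. So $\dim W=n$, and both projections are
finite and surjective. Our main technical result, proved in \S\ref{s:frob}, is the following.

\begin{thm}\label{t:frob}
There are $\eps<1$, a $(p,\eps)$-correspondence $W$ and, for infinitely many $i$, a point
$Q_i\in X(\Kb)$ with $(P_i,Q_i)\in W$ and $h(Q_i)=h(P_i)$.
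\end{thm}

\begin{proof}[Proof of Theorem \ref{A} from Theorem \ref{t:frob}]
Suppose that $P_i\in X(\Kab)$ and $0<h(P_i)\to0$. A subsequence is generic in some
positive-dimensional subvariety of $X_{\Kb}$. Enlarge $K$ and replace $X$ by this subvariety.
Theorem \ref{t:frob} gives $h(P_i)=h(Q_i)=p\,h(P_i)$ for some $i$, a contradiction.

For the second assertion, let $k\le D$. The bundle $L^{\boxtimes k}$ descends to $\Sym^kX$ and
polarizes the map induced by $f$. If $P$ has degree $k$ over $\Kab$, its conjugates over $\Kab$
define a point of $(\Sym^kX)(\Kab)$ of canonical height $k\hat h_f(P)$. Apply the first
assertion to $\Sym^kX$.
\end{proof}

\begin{lem}\label{l:limit}
Let $(a_i,b_i)$ be generic and small in a subvariety $W\subset X\times X$ that dominates the
first factor. Suppose that $d(\Fr_qa_i^w,b_i^w)\le\eps<1$ for most $w$. Then $W$ is a
$(q,\eps)$-correspondence. On the normalization of each geometric component of $W$, the two
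pullbacks of $L$ satisfy $L_2\sim_\Q qL_1$.
\end{lem}

\begin{proof}
By (E) the inequality holds on $\Sigma(W)$, and by (M) on $W^{\an}$. So $\dim W=n$. Each
geometric component specializes to a multiple of the graph of $\Fr_q$ on $\cX_{\overline\F_p}$,
and on this graph $L_2=qL_1$. On the normalization of the component, put
$\overline M=\overline L_2-q\overline L_1$ and $\overline H=\overline L_1+\overline L_2$.
Intersection numbers are invariant under specialization, so $M\cdot H^{n-1}=0$, and
$M^2\cdot H^{n-2}=0$ if $n\ge2$.

Zhang's inequality gives $\overline H^{n+1}=0$. Hence the nonnegative numbers
$\overline L_1^k\cdot\overline L_2^{n+1-k}$ all vanish. Let $\overline H'$ be $\overline H$ plus
a bundle of degree one from the base. Then
\[
\overline M^2\cdot(\overline H')^{n-1}=\overline M^2\cdot\overline H^{n-1}+(n-1)M^2\cdot H^{n-2}=0,
\]
and $q\overline H'\pm\overline M$ are nef. By (H), $M\sim_\Q0$ and $h(b)-qh(a)$ is constant. The
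small points show that the constant is $0$.
\end{proof}

Lifting the $P_i$ gives a generic small sequence in any $(q,\eps)$-correspondence. So the last
assertion of the lemma holds for all of them.

\begin{lem}\label{l:finite}
For $0\le\eps<1$ there are only finitely many $(1,\eps)$-correspondences. Let $R_\eps$ be their
union. If $(a_i)$ is generic and small in $X$, $(b_i)$ is small, and $d(a_i^w,b_i^w)\le\eps$ for
most $w$, then $(a_i,b_i)\in R_\eps$ for all large $i$, and $(b_i)$ is generic.
\end{lem}

\begin{proof}
If there were infinitely many, the closure of their union would have a component $V$ of
dimension $>n$ in which those contained in $V$ are dense. As $V$ has only countably many
subvarieties, we can choose from them a generic small sequence of $V$. By Lemma \ref{l:limit},
$\dim V=n$, a contradiction. For the second assertion, every subsequence of $(a_i,b_i)$ has a
further subsequence which is generic in some $W$, and Lemma \ref{l:limit} applies to $W$.
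\end{proof}

\section{Rigidity at the generic point}\label{s:rigid}

\subsection*{The generic point and its neighbours}
Let $F=K(X)$, and let $\eta$ be the generic point of the special fibre of $\cX$. The $p$-adic
completion of $\cO_{\cX,\eta}\otimes_{\Z_p}\cO_{\Cp}$ is the valuation ring of a field
$\cK\supset F$, the completed residue field of the unique point of $\Sigma(X)$. Its value group
is that of $\Cp$, and its residue field is the function field of $\cX_{\overline\F_p}$. Let $\bC$
be the completion of an algebraic closure of $\cK$. Inside $\bC$, let $\cH$ be the closure of
the maximal unramified extension of $\cK$, and let $\Omega$ be the algebraic closure of $F$.
Put $G_F=\Gal(\Omega/F)$, and let $x\in X(F)$ be the generic point.

The \emph{locus} of a finite family of points is its Zariski closure over $K$. A family
$(a_\iota)$ is a \emph{specialization} of a family $(y_\iota)$ if each finite subfamily lies on
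the locus of the corresponding subfamily of $(y_\iota)$.

For $y,z\in X(\Omega)$, each with locus $X$, write $y\sim_\eps z$ if $(y,z)\in R_\eps$. This is an
equivalence relation. Indeed, if $y\sim_\eps z\sim_\eps z'$, the locus of $(y,z,z')$ surjects onto
that of $(y,z')$, which is therefore a $(1,\eps)$-correspondence. The relation $\sim_0$ is
equality. The class $[x]_\eps$ is finite and $G_F$-stable. Put $[x]=\bigcup_{\eps<1}[x]_\eps$.

Let $(y_\iota)$ be a finite family in $[x]$ that includes $x$, and let $V$ be its locus. Then $V$
is finite over $X$, and its reduction is supported on the diagonal copy of $\cX_{\overline\F_p}$.
So $\Sigma(V)$ is the fibre over $\Sigma(X)$, that is:
\begin{equation}\label{e:shilov}
\Sigma(V)\text{ consists of the points defined by the conjugates }(\tau y_\iota),\quad\tau\in G_F.
\end{equation}

Let $y\in[x]$. There is a unique isometric $\Cp$-embedding $g_y:\cH\to\bC$ that sends $x$ to $y$
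and induces the identity on the residue field. It satisfies
\begin{equation}\label{e:lip}
|g_y(z)-z|\le d(x,y)\qquad(z\in\cO_\cH).
\end{equation}
To see this, note that $x$ and $y$ define homomorphisms $\cO_{\cX,\eta}\to\cO_\bC$ that agree
modulo the elements of absolute value $\le d(x,y)$. Extend to $\cO_\cK$ by linearity and
continuity, and to $\cO_\cH$ by Hensel's lemma and continuity. If $y\in X(\cH)$, then
$g_y(\cH)\subset\cH$.

Let $F_\eps\subset F$ be the field of definition over $K$ of the finite set $[x]_\eps$. The
conjugates of $x$ over $F_\eps$ are exactly the points of $[x]_\eps$. Let $\cK_\eps$ be the closure
of $\Cp F_\eps$ in $\cK$. These fields decrease as $\eps$ increases. Since $g_y$ sends the Chow
coordinates of $[x]_\eps$ to those of $[y]_\eps$,
\begin{equation}\label{e:quot}
y\sim_\eps y'\iff g_y=g_{y'}\text{ on }\cK_\eps\qquad(y,y'\in[x]).
\end{equation}
The $\cK_\eps$-embeddings of $\cK=\cK_\eps F$ in $\bC$ are the $g_y$ with $y\in[x]_\eps$. By
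\eqref{e:lip}, the residue extension of $\cK/\cK_\eps$ is purely inseparable. Its degree is
$[\cK:\cK_\eps]$. This follows from the stability theorem \cite[Theorem 1.1]{Ku}: a valued function
field over $\Cp$ whose transcendence degree equals that of its residue extension is defectless.
So the following lemma, a form of the $p$-adic Rolle theorem, applies to $\cK_\eps/\cK_{\eps'}$
whenever $\eps\le\eps'$. Put
\[
\lambda=|p|^{1/(p-1)}.
\]

\begin{lem}\label{l:rolle}
Let $A/B$ be a finite extension of complete subfields of $\bC$ whose residue extension
$\tilde A/\tilde B$ is purely inseparable of degree $[A:B]$. If $\iota\ne\iota'$ are $B$-embeddings
$A\to\bC$, then $|\iota z-\iota'z|\ge\lambda$ for some $z\in\cO_A$.
\end{lem}

\begin{proof}
We may assume that $\iota'$ is the inclusion. Lifts of a basis of $\tilde A/\tilde B$ form a basis of
$\cO_A$ over $\cO_B$. So $m(\sigma)=\max_{z\in\cO_A}|\sigma z-z|$ exists for
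$\sigma\in\Gal(\overline B/B)$. The $\sigma$ with $m(\sigma)<\lambda$ form a subgroup containing
$\Gal(\overline B/A)$. Replace $B$ by its fixed field; the hypotheses persist. Now $m(\sigma)<\lambda$
for all $\sigma$, and we must show that $[A:B]=p^e$ equals $1$.

Write $\Tr(\cO_A)=c\,\cO_B$. Then $|c|\ge|\Tr(1)|=|p|^e$. The map $c^{-1}\Tr$ reduces to a nonzero
$\tilde B$-linear form $\ell$ on the field $\tilde A$. The pairing $\ell(zz')$ is therefore perfect,
and it remains perfect after extending scalars to $\tilde A$. Choose $b_1,\dots,b_e\in\cO_A$ whose
residues generate $\tilde A$ through a tower of extensions of degree $p$. The monomials in the $b_k$
with exponents $<p$ form a basis, so
\[
\prod_{k=1}^e(1\otimes b_k-b_k\otimes1)^{p-1}
\]
has nonzero image in $\tilde A\otimes_{\tilde B}\tilde A$. This image pairs nontrivially with some
$1\otimes z$, where $z\in\cO_A$. In other words,
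\[
\Bigl|\sum_{\sigma:A\to\bC}\sigma(z)\prod_{k=1}^e(\sigma b_k-b_k)^{p-1}\Bigr|=|c|\ge|p|^e,
\]
the sum being over the $B$-embeddings. If $e\ge1$, each term has absolute value
$<\lambda^{e(p-1)}=|p|^e$. Hence $e=0$.
\end{proof}

\subsection*{Analytic families}
Let $\Lambda=\Q_p/\Z_p$, and fix an isomorphism $\zeta:\Lambda\to\mu_{p^\infty}(\Cp)$. We apply it
coordinatewise on $\Lambda^r$. Put $\lambda_c=|\zeta(p^{-c})-1|=\lambda^{1/p^{c-1}}$ for $c\ge1$.

Let $k$ be $\Cp$ or $\bC$. The \emph{Fourier coefficients of level $c$} of a function
$\phi:\Lambda^r\to k$ are
\[
\hat\phi(m+p^c\Z_p^r)=p^{-cr}\sum_{\alpha\in\Lambda^r[p^c]}\zeta(-m\cdot\alpha)\phi(\alpha)
\qquad(m\in\Z_p^r).
\]
They form a finitely additive distribution on $\Z_p^r$. Recall the isomorphism between
$\cO_k$-valued measures on $\Z_p^r$ and the ring $\cO_k[[u-1]]=\cO_k[[u_1-1,\dots,u_r-1]]$. It shows
that all Fourier coefficients lie in $\cO_k$ if and only if $\phi(\alpha)=\Phi(\zeta(\alpha))$ for
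some $\Phi\in\cO_k[[u-1]]$. In that case $\Phi=\int u^m\,d\hat\phi(m)$ is unique, and the coefficients
of $\Phi$ have the same sup norm as the Fourier coefficients.

A map $\phi:\Lambda^r\to X(k)$ is \emph{analytic} if it has values in a unit chart and its coordinates
there are functions of this kind. We denote its vector of power series by the corresponding capital
letter. For two analytic maps in a common unit chart, $\|\phi-\psi\|$ is the sup norm of the
coefficients of $\Phi-\Psi$. They are \emph{congruent} if all these coefficients have absolute value
$<1$. These notions do not depend on the unit chart containing $\phi(0)$. They are preserved by
precomposition with translations and with $\GL_r(\Z_p)$. Also
\begin{equation}\label{e:transl}
d(\phi(\alpha),\psi(\alpha))\le\|\phi-\psi\|,\qquad
\|\phi(\cdot+\nu)-\phi\|\le\lambda_c\quad(\nu\in\Lambda^r[p^c]).
\end{equation}

If $t:\Lambda\to[x]$ is analytic, there is an $\cO_{\Cp}$-algebra homomorphism
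\[
\delta_t:\cO_\cH\to\cO_\bC[[u-1]]\quad\text{with}\quad\delta_t(z)(\zeta(\alpha))=g_{t(\alpha)}(z).
\]
Indeed, the power series of $t$ define $\delta_t$ on $\cO_{\cX,\eta}$, hence on $\cO_\cK$. It extends
uniquely to \'etale extensions so as to equal $g_{t(0)}$ at $u=1$, and then to $\cO_\cH$ by continuity.
The formula follows from the uniqueness of $g_{t(\alpha)}$.

\begin{lem}[Rigidity]\label{l:rigid}
Let $t,t':\Lambda\to[x]$ be analytic, with $t(0)\sim_\eps t'(0)$. Then $t$ and $t'$ are congruent if and
only if $t(\alpha)\sim_\eps t'(\alpha)$ for all $\alpha$. In particular, congruent maps with $t(0)=t'(0)$
are equal.
\end{lem}

\begin{proof}
If a series in $\cO_\bC[[u-1]]$ has nonzero reduction, its absolute value at $\zeta(p^{-c})$ tends to $1$
as $c\to\infty$. This proves the ``if'' part.

Suppose that $t$ and $t'$ are congruent and, by induction, that $t(\alpha)\sim_\eps t'(\alpha)$ on
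$\Lambda[p^{c-1}]$. Let $z\in\cO_{\cK_\eps}$. The series $\delta_t(z)-\delta_{t'}(z)$ has zero reduction,
and it vanishes on $\mu_{p^{c-1}}$ by \eqref{e:quot}. So it is $u^{p^{c-1}}-1$ times an integral series
with zero reduction. For $\alpha\in\Lambda[p^c]$ this gives
\[
|g_{t(\alpha)}(z)-g_{t'(\alpha)}(z)|<\lambda .
\]
Choose $\eps'\ge\eps$ with $t(\alpha),t'(\alpha)\in[x]_{\eps'}$. Lemma \ref{l:rolle} for
$\cK_\eps/\cK_{\eps'}$ shows that $g_{t(\alpha)}=g_{t'(\alpha)}$ on $\cK_\eps$. Conclude by \eqref{e:quot}.
\end{proof}

\section{The formal torus attached to a height}\label{s:frames}

Let $T$ be the set of maps $t:\Lambda\to[x]$ with $t(0)=x$ such that $\tau t=\tau\circ t$ is analytic for
\emph{every} $\tau\in G_F$. By \eqref{e:shilov} and (M), applied to Fourier coefficients, every
specialization of $t\in T$ with values in $X(\Cp)$ or $X(\bC)$ is analytic. In the same way,
$t(\Lambda[p^c])\subset[x]_{\lambda_c}$.

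For $y,z\in[x]\cap X(\cH)$ put $y\cdot z=g_y(z)$. This point lies in $[x]\cap X(\cH)$, because
$(y,y\cdot z)$ and $(x,z)$ have the same locus. By uniqueness, $g_{y\cdot z}=g_yg_z$. So we obtain a monoid
with identity $x$.

\begin{prop}\label{p:T}
The elements of $T$ take values in $X(\cH)$, and they are homomorphisms whose images commute with each
other. Under pointwise multiplication, $T$ is a free $\Z_p$-module of finite rank, on which $G_F$ acts
linearly. Moreover,
\begin{equation}\label{e:equiv}
\tau\circ g_y\circ t=g_{\tau y}\circ\tau t\qquad(t\in T,\ y\in[x],\ \tau\in G_F).
\end{equation}
\end{prop}

\begin{proof}
If $\sigma$ is in the inertia group of $\overline\cK/\cK$, then $\sigma t$ is congruent to $t$ and has the
same value at $0$. So $\sigma t=t$ by Lemma \ref{l:rigid}. Thus the values and the power series of $t$ are
defined over $\cH$.

Let $y\in[x]_\eps$. The map $t'=g_y\circ t$ has values in $[x]$, and is analytic and congruent to $t$. By
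Lemma \ref{l:rigid}, $t'(\alpha)\sim_\eps t(\alpha)$ for all $\alpha$. Hence
$\tau t'(\alpha)\sim_\eps\tau t(\alpha)$. The map $\tau t'$ is a specialization of $t$, so it is analytic.
By the other direction of Lemma \ref{l:rigid}, it is congruent to $\tau t$. So the two sides of
\eqref{e:equiv} are congruent. They agree at $0$, so they are equal.

Let $s,t\in T$ and $\beta\in\Lambda$. The three maps sending $\alpha$ to
\[
s(\beta)\cdot t(\alpha),\qquad t(\alpha)\cdot s(\beta),\qquad t(\beta+\alpha)
\]
are analytic and congruent to $t$. For the second, the power series is $\delta_t(s(\beta))$, which is
congruent to $\delta_t(x)$. By Lemma \ref{l:rigid} the first two maps are equal, and for $s=t$ all three are.
So the elements of $T$ are homomorphisms with commuting images.

The map $(\alpha,\beta)\mapsto s(\beta)\cdot t(\alpha)$ is analytic: apply $\delta_s$ to the coefficients of
the series of $t$. Hence $s\cdot t$ is analytic. By \eqref{e:equiv}, $\tau(s\cdot t)=\tau s\cdot\tau t$, so
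$s\cdot t\in T$. Thus $T$ is a $\Z_p$-module, with $a\in\Z_p$ acting by $t\mapsto t(a\,\cdot)$, and $G_F$ acts
linearly.

The module $T$ is torsion-free, as $\Lambda$ is divisible. Membership in $T$ is tested on the groups
$\Lambda[p^c]$, so $T$ is the inverse limit of its finite groups of restrictions to them. If $t$ is trivial on
$\Lambda[p]$, then $t(\alpha)=t'(p\alpha)$ for a map $t'$. The Fourier coefficients of $\tau t'$ are among those
of $\tau t$, so $t'\in T$. Hence $T/pT$ is finite, and $T$ is finitely generated.
\end{proof}

Choose a basis $t_1,\dots,t_r$ of $T$ (possibly $r=0$), and put
\[
\phi_0:\Lambda^r\to[x],\qquad\phi_0(\alpha_1,\dots,\alpha_r)=t_1(\alpha_1)\cdots t_r(\alpha_r).
\]
By the proof above, $\phi_0$ is an analytic homomorphism, and it is injective on $\Lambda^r[p]$. The elements
of $T$ are the maps $\alpha\mapsto\phi_0(\alpha v)$ with $v\in\Z_p^r$. Every element of $\Lambda^r$ has the form
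$\alpha v$. Consequently
\begin{equation}\label{e:rho}
\tau\phi_0=\phi_0\circ\rho(\tau)\quad\text{with }\rho(\tau)\in\GL_r(\Z_p)\qquad(\tau\in G_F),
\end{equation}
and \eqref{e:equiv} holds with $\phi_0$ in place of $t$.

For an analytic map $\phi$ on $\Lambda^r$, let $D\Phi$ be the $N\times r$ Jacobian matrix of $\Phi$ at $u=1$.
Let $J(\phi)$ be the largest absolute value of its $r\times r$ minors, with $J=1$ if $r=0$. This number does not
depend on the unit chart, and it is invariant under $\GL_r(\Z_p)$. Call $v\in\Z_p^r$ \emph{primitive} if
$v\not\equiv0\bmod p$. For such $v$,
\begin{equation}\label{e:der}
|D\Phi\,v|\ge J(\phi),\qquad
\Bigl|\frac{\Phi(\zeta(v/p))-\Phi(1)}{\zeta(1/p)-1}-D\Phi\,v\Bigr|\le\lambda .
\end{equation}
For the first inequality, complete $v$ to a basis. For the second, expand $\Phi(u^{v_1},\dots,u^{v_r})$ in
powers of the single variable $u-1$.

\begin{lem}\label{l:J}
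We have $J(\phi_0)=1$ and $r\le n$.
\end{lem}

\begin{proof}
The group $\Lambda^r[p]$ acts faithfully on $\cH$ through $\nu\mapsto g_{\phi_0(\nu)}$. By the normal basis
theorem there are $z_1,\dots,z_r\in\cH^\times$ such that $g_{t_k(1/p)}$ multiplies $z_k$ by $\zeta(1/p)$ and fixes
$z_l$ for $l\ne k$. Scaling by $\Cp^\times$, we may assume $|z_l|=1$.

The maps $\partial_k=\frac{d}{du}\delta_{t_k}|_{u=1}$ induce $\overline\F_p$-derivations from the residue field
of $\cH$ to that of $\bC$. As in \eqref{e:der}, $\partial_kz_k\equiv z_k$ and $\partial_kz_l\equiv0$ for $l\ne k$.
So these derivations are linearly independent. The residue field of $\cH$ is separable algebraic over the function
field of $\cX_{\overline\F_p}$. Hence its derivations form a space of dimension $n$, and they are determined by
their values on the coordinates of $x$. For the $\partial_k$ these values are the reduced columns of $D\Phi_0$.
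\end{proof}

\begin{defn}
A \emph{frame} is a map $\phi\circ\gamma$, where $\phi:\Lambda^r\to X(\Kb)$ is a specialization of $\phi_0$ and
$\gamma\in\GL_r(\Z_p)$. It is a frame \emph{at} $P$ if its value at $0$ is $P$.
\end{defn}

For the Weil height on $\PP^1$, a frame at $P$ is a parametrization of $P\cdot\mu_{p^\infty}$.

\begin{prop}\label{p:frames}\leavevmode
\begin{enumerate}
\item[(a)] Frames are stable under $\Gal(\Kb/K)$ and under translations of $\Lambda^r$. The height is constant on a
frame $\phi$, and $\phi^w$ is analytic for all $w\in\cE$.
\item[(b)] There is a frame at every $P\in X(\Kb)$. If $P$ is a smooth point, it is unique up to $\GL_r(\Z_p)$.
\item[(c)] Let $\phi$ be a frame at a smooth point $P$, and let $(P,P')\in R_\eps(\Kb)$. There is a frame $\psi$ at
$P'$ with $\|\phi^w-\psi^w\|\le\eps$ for all $w\in\cE$.
\item[(d)] Let $\phi,\psi$ be frames at the same smooth point, and let $\lambda\le\eps<1$. If
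$\|\phi^w-\psi^w\|\le\eps<J(\phi^w)$ for one $w$, then $\phi=\psi$.
\item[(e)] If $\phi_i$ is a frame at $P_i$ and $\eps<1$, then $J(\phi_i^w)>\eps$ for most $w$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The translate $\phi_0(\cdot+\beta)=g_{\phi_0(\beta)}\circ\phi_0$ has the same loci as $\phi_0$. The height is
constant because $\phi_0$ has values in $[x]$. Analyticity follows from \eqref{e:rho}, \eqref{e:shilov} and (M).

(b) Let $U_c$ be the locus of $\phi_0|_{\Lambda^r[p^c]}$. The maps $U_{c+1}\to U_c\to X$ are finite and surjective,
which gives existence. By \eqref{e:rho}, $K(U_c)/F$ is Galois, and its group permutes the coordinates through $\rho$.
This group is transitive on the geometric fibre of the normalization of $U_c$ over a normal point of $X$, hence on
the fibre of $U_c$. So two frames at $P$ agree on each $\Lambda^r[p^c]$ up to $\GL_r(\Z_p)$. Conclude by compactness
of $\GL_r(\Z_p)$.

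(c) Let $(x,y)$ be a generic point of a component of $R_\eps$ that contains $(P,P')$. Put $\psi_0=g_y\circ\phi_0$;
it has the same loci as $\phi_0$. By \eqref{e:equiv} and \eqref{e:lip},
$\|\tau\psi_0-\tau\phi_0\|\le d(x,\tau y)\le\eps$ for all $\tau\in G_F$. Apply \eqref{e:shilov} and (M) to the Fourier
coefficients of the difference. The same bound follows for every specialization of $(\phi_0,\psi_0)$ over $\Cp$.
As in (b), $(P,P')$ extends to a specialization of $(\phi_0,\psi_0)$ over $\Kb$. Precompose both maps with an element
of $\GL_r(\Z_p)$ that turns the first into $\phi$.

(d) By (b), $\psi=\phi\circ\gamma$. Suppose $\gamma\ne1$, and write $\gamma=1+p^kM$ with $k\ge0$ and
$M\not\equiv0\bmod p$. Choose $v'\in\Z_p^r$ such that $v=Mv'$ is primitive. We work at $w$, modulo the ideal
$\{|z|\le\eps\}$, which contains $p$. We show that $D\Phi\,v\equiv0$, contradicting \eqref{e:der}.

If $k=0$, this follows from $D\Phi\,\gamma\equiv D\Phi$. Let $k\ge1$. The measure $\hat\phi$ is invariant under
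${}^t\gamma$ modulo our ideal, and
\[
D\Phi\,v=\int m\cdot v\;d\hat\phi(m)\equiv\sum_{m\bmod p}(m\cdot v)\,\hat\phi(m+p\Z_p^r).
\]
If $m\cdot v\not\equiv0\bmod p$, then ${}^tMm\not\equiv0\bmod p$. On the classes modulo $p^{k+1}$ inside $m+p\Z_p^r$,
the matrix ${}^t\gamma$ acts as translation by $p^k\,{}^tMm$. All its orbits there have length $p$. Hence
$\hat\phi(m+p\Z_p^r)\equiv0$, and every term of the sum vanishes.

(e) We may assume that $\phi_i$ is a specialization of $\phi_0$ and that $\eps\ge\lambda$. Let $\nu_1,\dots,\nu_r$ be the
standard basis of $\Lambda^r[p]$. Using homogeneous coordinates of norm $1$, put
\[
J'(\phi)=\lambda^{-r}\,|\phi(0)\wedge\phi(\nu_1)\wedge\dots\wedge\phi(\nu_r)|.
\]
This is a continuous function on $U_1^{\an}$. By \eqref{e:der}, $\max(J',\lambda)=\max(J,\lambda)$ on analytic maps. So
$J'=1$ on $\Sigma(U_1)$, by Lemma \ref{l:J}, \eqref{e:rho} and \eqref{e:shilov}. The restrictions of the $\phi_i$ to
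$\Lambda^r[p]$ form a generic small sequence in $U_1$. Apply (E).
\end{proof}

\section{Removing wild ramification}\label{s:descent}

For $\sigma\in\Gal(\overline\Q_p/\Q_p)$ and $w\in\cE$, put $\sigma_w=w^{-1}\sigma w\in\Gal(\Kb/K)$. Changing $w$
conjugates $\sigma_w$. Therefore
\begin{equation}\label{e:ab}
\sigma_w|_{\Kab}\text{ does not depend on }w.
\end{equation}
Let $\chi$ be the cyclotomic character. For a frame $\phi$, define a frame $\sigma_w*\phi$ by
\[
(\sigma_w*\phi)(\alpha)=\sigma_w\bigl(\phi(\chi(\sigma)^{-1}\alpha)\bigr).
\]
If $\Phi^w$ is the series of $\phi^w$, then the series of $(\sigma_w*\phi)^w$ is $\sigma\Phi^w$, obtained by applying
$\sigma$ to the coefficients.

Let $\breve\Q_p$ be the completed maximal unramified extension of $\Q_p$. Let $e_0$ be the prime-to-$p$ part of
$|\GL_n(\F_p)|$. For $j\ge1$ put
\[
\zeta_j=\zeta(p^{-j}),\qquad\varpi_j=(\zeta_j-1)^{1/e_0},\qquad E_j=\breve\Q_p(\varpi_j).
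\]
The field $E_j$ is the unique extension of $\breve\Q_p(\zeta_j)$ of degree $e_0$. So it is stable under
$\Gal(\overline\Q_p/\Q_p)$, and $E_j=E_1(\zeta_j)$. Let $I_j\subset\Gal(\overline\Q_p/\Q_p)$ be the subgroup fixing $E_j$.
Then $\chi(I_j)=1+p^j\Z_p$, and the fixed field of $I_j$ in $\Cp$ is $E_j$ by the Ax--Sen--Tate theorem.

\begin{lem}\label{l:sen}
Let $\phi$ be a frame at a smooth point $P\in X(\Kab)$. There is $m$ such that $\Phi^w$ has coefficients in $E_m$ for all
$w$ with $J(\phi^w)>0$.
\end{lem}

\begin{proof}
By the local Kronecker--Weber theorem, all the $P^w$ are defined over $E=\breve\Q_p(\zeta_m)$ for some $m\ge1$. Let
$\sigma$ fix $E$. Then $\sigma_w*\phi$ is a frame at $P$, so it equals $\phi\circ\gamma_\sigma$ with
$\gamma_\sigma\in\GL_r(\Z_p)$. If $\Theta$ is an invertible $r\times r$ submatrix of $D\Phi^w$, then
$\gamma_\sigma=\Theta^{-1}\sigma(\Theta)$. So $\sigma\mapsto\gamma_\sigma$ is a continuous representation of the absolute
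Galois group of $E$, which becomes trivial as a semilinear representation over $\Cp$.

Sen's theorem \cite[Corollary to Theorem 11]{Sen} says that inertia has finite image in such a representation. The
residue field of $E$ is algebraically closed, so the whole image is finite. Since $r\le n<p-1$, the group $\GL_r(\Z_p)$
has no element of order $p$. So the order of the image divides $e_0$, and the representation is trivial on $I_m$.
\end{proof}

The next lemma is a variant of Tate's estimate for normalized traces \cite{Ta}. Put $\eps_c=\lambda_c^{1/2}$. For $j>c$
and $\alpha\in\Lambda[p^c]$, let $\sigma_\alpha\in\Gal(E_j/E_1)$ be the element with
$\sigma_\alpha\zeta_j=\zeta(\alpha)\zeta_j$.

\begin{lem}\label{l:tate}
Let $j>c\ge1$ and $z\in\cO_{E_j}$. Then $|\sigma_\alpha z-z|\le\eps_c$ for $\alpha\in\Lambda[p^c]$. The Fourier coefficients
of level $c$ of $\alpha\mapsto\sigma_\alpha z$ have absolute value at most $\lambda_j^{-p^c}$.
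\end{lem}

\begin{proof}
Put $Y=(\zeta(\alpha)-1)/(\zeta_j-1)$, so that $|Y|\le\lambda_c/\lambda_j\le\eps_c$. As $\sigma_\alpha$ has $p$-power order,
$\sigma_\alpha\varpi_j/\varpi_j$ has residue $1$. Hence $\sigma_\alpha\varpi_j=\varpi_j(1+\zeta_jY)^{1/e_0}$, where the root
is given by the binomial series. The element $z$ is a polynomial in $\varpi_j$ over $\cO_{\breve\Q_p}$. So
\[
\sigma_\alpha z=z+\sum_{k\ge1}b_kY^k,
\]
with $|b_k|\le1$ and $b_k$ independent of $\alpha$. This gives the first bound. The Fourier coefficients of
$(\zeta(\alpha)-1)^k$ are the coefficients of $(u-1)^k$ in $\Z[u]/(u^{p^c}-1)$. They are divisible by
$p^{\lfloor k/p^c\rfloor}$. Since $|p|\le\lambda_j^{p^c}$, we have
$|p|^{\lfloor k/p^c\rfloor}\lambda_j^{-k}\le\lambda_j^{-p^c}$.
\end{proof}

Fix a frame $\phi_i$ at each $P_i$, and put
\[
\cE_{i,c}=\{w\in\cE:J(\phi_i^w)>\eps_c\}.
\]
These sets decrease with $c$. For fixed $c$ their measure tends to $1$, by Proposition \ref{p:frames}(e). We discard the
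finitely many $i$ for which $\cE_{i,1}$ is empty.

Let $j_i\ge1$ be the least integer with the following property: there is $\beta_i\in\Lambda^r$ such that, for
\[
\psi_i=\phi_i(\cdot-\beta_i),
\]
the series $\Psi_i^w$ has coefficients in $E_{j_i}$ for all $w\in\cE_{i,1}$. It exists by Lemma \ref{l:sen}. We fix such a
$\beta_i$. Note that $\psi_i(\beta_i)=P_i$.

\begin{prop}\label{p:descent}
The sequence $(j_i)$ is bounded.
\end{prop}

\begin{proof}
Suppose not, and pass to a subsequence with $j_i\to\infty$. We often omit the index $i$. For each fixed $c$, the assertions
below hold for all large $i$.

\smallskip
\emph{Step 1: for $\alpha\in\Lambda[p^c]$ there is a frame $\psi_\alpha$ whose series at every $w\in\cE_{i,c}$ is
$\sigma_\alpha\Psi^w$.}

Lift $\sigma_\alpha$ to $\sigma\in I_1$, and put $a=\chi(\sigma)$. We must show that $\sigma_w*\psi$ is independent of
$w\in\cE_{i,c}$. Its value at $a\beta$ is $P'=\sigma_wP$, which is independent of $w$ by \eqref{e:ab}. By Lemma \ref{l:tate},
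\[
\|(\sigma_w*\psi)^w-\psi^w\|\le\eps_c\qquad(w\in\cE_{i,1}).
\]
In particular, $P'$ and $\psi(a\beta)$ are at distance $\le\eps_c$ for most $w$. Both have height $h(P)$, and the sequence of
points $P'$ is generic. By Lemma \ref{l:finite}, $(\psi(a\beta),P')\in R_{\eps_c}$ and both points are smooth.

Apply Proposition \ref{p:frames}(c) to $\psi(\cdot+a\beta)$, and translate back. We obtain a frame $\psi_\alpha$ with
$\psi_\alpha(a\beta)=P'$ and $\|\psi_\alpha^w-\psi^w\|\le\eps_c$ for all $w$. For $w\in\cE_{i,c}$, consider the frames
\[
\psi_\alpha(\cdot+a\beta)\qquad\text{and}\qquad(\sigma_w*\psi)(\cdot+a\beta)=\sigma_w*\phi .
\]
Both are frames at $P'$, and they are within $\eps_c$ of each other at $w$. Also $J((\sigma_w*\phi)^w)=J(\phi^w)>\eps_c$. They
are equal by Proposition \ref{p:frames}(d). This proves the claim. Since the sets $\cE_{i,c}$ are nested and nonempty,
$\psi_\alpha$ does not depend on $c$.

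\smallskip
\emph{Step 2: in the limit, the frames $\psi_\alpha$ define an element of $T$.}

Put $y_i(\alpha)=\psi_\alpha(\beta)$. Then $y_i(0)=P_i$ and $h(y_i(\alpha))=h(P_i)$. Let $w\in\cE_{i,c}$, and write
$\Psi^w=\sum_Ia_I(u-1)^I$ in a unit chart. Then
\[
y_i(\alpha)^w=\sum_I\sigma_\alpha(a_I)\,(\zeta(\beta)-1)^I\qquad(\alpha\in\Lambda[p^c]).
\]
By Lemma \ref{l:tate}, $d(y_i(\alpha)^w,P_i^w)\le\eps_c$, and the Fourier coefficients of level $c$ of $y_i^w$ are bounded by
$\lambda_{j_i}^{-p^c}$. This bound tends to $1$. By Lemma \ref{l:finite}, $(P_i,y_i(\alpha))\in R_{\eps_c}$ and $y_i(\alpha)$ is
a smooth point.

Pass to a diagonal subsequence such that, for every $c$, the tuples $y_i|_{\Lambda[p^c]}$ eventually form a generic sequence in a
subvariety $V_c$. The projections $V_{c+1}\to V_c\to V_0=X$ are finite and surjective. Choosing compatible generic points gives a
map $t:\Lambda\to[x]$ with $t(0)=x$, such that $V_c$ is the locus of $t|_{\Lambda[p^c]}$.

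For $b>1$, consider the tuples that lie in a common unit chart and whose Fourier coefficients of level $c$ are bounded by $b$
there. They form a closed subset of $V_c^{\an}$. By (E) and \eqref{e:shilov}, it contains $\tau t|_{\Lambda[p^c]}$ for every
$\tau\in G_F$. There are only finitely many charts, so letting $b\to1$ and $c\to\infty$ shows that every $\tau t$ is analytic.
Hence $t\in T$.

\smallskip
\emph{Step 3: lowering $j$.}

By Step 2, $t(1/p)=\phi_0(\nu_0)$ for some $\nu_0\in\Lambda^r[p]$. The pair $(P_i,y_i(1/p))$ is a specialization of
$(x,\phi_0(\nu_0))$, so it extends to a specialization of $\phi_0$. By Proposition \ref{p:frames}(b), $y_i(1/p)=\phi(\nu)$ for
some $\nu\in\Lambda^r[p]$.

Now $\psi_{1/p}(\cdot+\beta)$ and $\phi(\cdot+\nu)$ are frames at the smooth point $y_i(1/p)$. At $w\in\cE_{i,1}$ both are within
$\eps_1$ of $\phi$, so both have $J>\eps_1$. By Proposition \ref{p:frames}(d) they are equal. Thus $\psi_{1/p}=\psi(\cdot+\nu)$.

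Put $a=1+p^{j-1}$. Every $\sigma\in I_{j-1}$ with $\chi(\sigma)=a$ restricts to $\sigma_{1/p}$ on $E_j$. By Step 1 with $c=1$, for
all such $\sigma$ we have
\[
\sigma_w*\psi=\psi(\cdot+\nu)\qquad\text{for all }w\in\cE_{i,1}.
\]
Choose $\beta'\in\Lambda^r$ with $p^{j-1}\beta'=-\nu$, and put $\psi'=\psi(\cdot+\beta')$. Then
\[
(\sigma_w*\psi')(\alpha)=(\sigma_w*\psi)(\alpha+a\beta')=\psi(\alpha+a\beta'+\nu)=\psi'(\alpha).
\]
These elements $\sigma$ topologically generate $I_{j-1}$, since $a$ topologically generates $\chi(I_{j-1})$. So the series of
$\psi'$ has coefficients in $E_{j-1}$ at every $w\in\cE_{i,1}$. This contradicts the minimality of $j$.
\end{proof}

\section{The lift of Frobenius}\label{s:frob}

\begin{proof}[Proof of Theorem \ref{t:frob}]
By Proposition \ref{p:descent}, we can fix $j$ with $j_i\le j$ for all $i$. Put $\eps=|\varpi_j|$, so that
$|p|\le\lambda_j\le\eps<1$. Choose $\vartheta\in\Gal(\overline\Q_p/\Q_p)$ that induces $z\mapsto z^p$ on the residue field and has
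$\chi(\vartheta)=1$. We fix $i$ and omit it where possible.

For $z\in\cO_{E_j}$ we have $|\vartheta z-z^p|\le\eps$. Let $w\in\cE_{i,1}$, and raise the coordinates of
$P^w=\Psi^w(\zeta(\beta))$ to the $p$-th power. The result is within $\eps$ of $(\vartheta\Psi^w)(\zeta(p\beta))$. That is,
\begin{equation}\label{e:frob}
d(\Fr_pP^w,Q(w)^w)\le\eps,\qquad\text{where }Q(w)=\vartheta_w\bigl(\phi((p-1)\beta)\bigr).
\end{equation}
Fix $w_0\in\cE_{i,1}$ and put $Q=Q(w_0)$. Then $h(Q)=h(P)$. We claim that \eqref{e:frob} holds with $Q$ in place of $Q(w)$.

By \eqref{e:ab}, $\vartheta_{w_0}=\vartheta_w\tau$ with $\tau\in\Gal(\Kb/\Kab)$. Since $\tau$ fixes $P$, we have
$\tau\phi=\phi\circ\gamma$ for some $\gamma\in\GL_r(\Z_p)$. So $\phi^{w\tau}=\phi^w\circ\gamma$, and hence $w\tau\in\cE_{i,1}$.
Put $\omega=\beta-\gamma\beta$. Then
\[
\psi^{w\tau}(\gamma^{-1}\alpha)=\psi^w(\alpha+\omega).
\]
So both $\Psi^w(u)$ and $\Psi^w(u\,\zeta(\omega))$ have coefficients in $E_j$. Apply to the second an element of $I_j$ with
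cyclotomic character $1+p^j$. This shows that $\psi$, and hence $\phi$, is invariant under translation by $p^j\omega$. But
$J(\phi^w)>\lambda$, so by \eqref{e:der} we have $\phi(\nu)\ne\phi(0)$ for every $\nu$ of order $p$. Therefore $p^j\omega=0$.

The points $Q$ and $Q(w)$ are the values of the frame $\vartheta_w\phi$ at $(p-1)\gamma\beta$ and at $(p-1)\beta$. By
\eqref{e:transl}, their distance at $w$ is at most $\lambda_j\le\eps$. This proves the claim.

Thus $d(\Fr_pP_i^w,Q_i^w)\le\eps$ for most $w$. A subsequence of $(P_i,Q_i)$ is generic in a subvariety $W$. By Lemma
\ref{l:limit}, $W$ is a $(p,\eps)$-correspondence.
\end{proof}

This completes the proof of Theorem \ref{A}.

\section{The classification}\label{s:class}

We use the following results of Ji, Song and Xie on polarized endomorphisms of normal projective varieties.
\begin{enumerate}
\item[(J1)] \cite[Theorem 1.5]{JSX} Two commuting polarized endomorphisms with multiplicatively independent polarization degrees
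are exceptional.
\item[(J2)] \cite[\S3; see also \S1.2, Step 2]{JSX} If $\pi:X\to Y$ is finite and surjective, $\pi\circ f=f_Y\circ\pi$, and $f_Y$ is
exceptional, then $f$ is exceptional.
\item[(J3)] \cite[Theorem 1.6]{JSX} Let $f$ be exceptional with CM. Let $P\in X(K)$ be preperiodic and outside the exceptional set of
$f$, which is a proper closed subset. Then the backward orbit of $P$ is Zariski dense and generates a virtually abelian extension of $K$.
\end{enumerate}

\begin{prop}\label{p:quot}
In the setting of \S\ref{s:corr}, assume that $X$ is normal. There are a finite surjective morphism $\pi:X\to Y$ onto a normal projective
variety, an ample $\Q$-line bundle $H$ with $\pi^*H\sim_\Q L$, and an endomorphism $g$ of $Y$, all over $K$, such that
\[
g^*H\sim_\Q pH,\qquad h=\hat h_g\circ\pi .
\]
If $h=\hat h_f$ for an endomorphism $f$ that is polarized by $L$ and extends to $\cX$, then $f$ descends to an endomorphism $f_Y$ that
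commutes with $g$, and $f_Y^*H\sim_\Q d_fH$.
\end{prop}

\begin{proof}
Take $\eps\ge|p|$ and $W$ as in Theorem \ref{t:frob}, and let $k=\#[x]_\eps$. Since $X$ is normal and $R_\eps$ is finite over $X$, the
assignment $x\mapsto[x]_\eps$ defines a morphism $X\to\Sym^kX$. The cycle attached to a point $a$ contains $a$, and all its points have
height $h(a)$. So this morphism is finite, and $h$ is constant on its fibres. Let $Y$ be the normalization of its image, and let
$\pi:X\to Y$ be the induced map. Then $h=h_Y\circ\pi$ for a function $h_Y$. Two generic points of $X$ have the same image in $Y$ exactly
when they are related by $\sim_\eps$.

Let $H$ be $1/k$ times the pullback to $Y$ of the bundle on $\Sym^kX$ defined by $L^{\boxtimes k}$. Pullback by a finite surjective
morphism of normal varieties is injective on $\Pic\otimes\Q$, as one sees by taking norms. So the last assertion of Lemma \ref{l:limit},
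applied on a cover of $X$ that splits $[x]_\eps$, gives $\pi^*H\sim_\Q L$.

Let $(a,b)$ and $(a',b')$ be generic points of $(p,\eps)$-correspondences, with $a\sim_\eps a'$. On the locus of $(a,b,a',b')$, the second
and fourth coordinates have equal heights and are at distance $\le\eps$. Hence $b\sim_\eps b'$. So $(\pi\times\pi)(W)$ does not depend on
the $(p,\eps)$-correspondence $W$, and it is finite and birational over the first factor. As $Y$ is normal, it is the graph of a morphism
$g$. Lemma \ref{l:limit} gives $g^*H\sim_\Q pH$. The function $h_Y$ is a Weil height for $H$ and satisfies $h_Y\circ g=p\,h_Y$. So
$h_Y=\hat h_g$.

An endomorphism of $\cX$ over $\Z_p$ does not increase distances, and it commutes with Frobenius modulo $p$. Also $h\circ f=d_fh$. So
$f\times f$ maps $(q,\eps)$-correspondences to $(q,\eps)$-correspondences. For $q=1$, this shows as above that $f$ descends to a morphism
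$f_Y$. For $q=p$, it shows that $f_Y\times f_Y$ preserves the graph of $g$. The relation $f_Y^*H\sim_\Q d_fH$ holds because it holds after
pullback to $X$.
\end{proof}

\begin{lem}\label{l:cm}
Let $A/K$ be an abelian variety. If the torsion points of degree at most $D$ over $\Kab$ are Zariski dense in $A$, then $A$ has complex
multiplication over $\Kb$.
\end{lem}

\begin{proof}
We may assume that $\dim A>0$ and that there is a generic sequence of torsion points $a_i$ of degree exactly $D$ over $\Kab$. List the
conjugates of $a_i$ over $\Kab$ as a point of $A^D$, starting with $a_i$. A subsequence of these points is generic in a subvariety
$B\subset A^D_{\Kb}$. By Raynaud's theorem \cite{Ra}, a subvariety with dense torsion is a torsion translate of an abelian subvariety. So
$B$ is a torsion translate of some $B_0$, and $B_0$ projects onto $A$.

Enlarge $K$ so that $B$ and all abelian subvarieties of $A^D\times A^D$ are defined over $K$. The map induced by $[2]$ on $\Sym^DA$ is
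polarized. For its canonical height, the image $Z$ of $B$ contains a generic sequence of $\Kab$-points of height $0$. By Theorem
\ref{t:frob}, $Z$ carries a $(p,\eps)$-correspondence $W$ for almost every prime $\mathfrak p$ of degree one.

Let $W'\subset B\times A^D$ be the preimage of $W$. It is finite over $B$, and its points above torsion points of $B$ have height $0$, so
are torsion. By Raynaud's theorem, its geometric components of dimension $\dim B$ are translates of abelian subvarieties.

For almost all $\mathfrak p$, the variety $A$ has good reduction, and $A^D\to\Sym^DA\subset\PP^N$ reduces to a morphism whose nonempty
geometric fibres are the orbits of the symmetric group. The set $W'$ is stable under this group acting on the second factor. So the
reduction of $W'$ contains the graph of Frobenius on the reduction of $B$. Hence some abelian subvariety $\Gamma\subset A^D\times A^D$
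reduces to the graph of Frobenius on the reduction of $B_0$.

Fix a prime $\ell$, and take $p\ne\ell$. Then $V_\ell\Gamma$ is the graph of a Frobenius element at $\mathfrak p$ acting on $V_\ell B_0$.
Since $\Gamma$ is defined over $K$, this element commutes with the action of $\Gal(\Kb/K)$. By Chebotarev's theorem, the Galois action on
$V_\ell B_0$ is abelian. So is the action on its quotient $V_\ell A$. By Faltings' theorems \cite{Fa} (see also \cite[Theorem 1.8]{JSX}),
$A$ has complex multiplication.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The implication (2)$\Rightarrow$(1) is clear. Preperiodic points are Zariski dense in $X$ \cite{Fk}, so (J3), applied over a finite
extension of $K$, gives (3)$\Rightarrow$(2). Theorem \ref{A} gives (1)$\Rightarrow$(2).

Assume (2), with $K'=K$. Choose a good prime such that $p\nmid d_f$ and $f$ extends to $\cX$. By Proposition \ref{p:quot} and (J1), $f_Y$ is
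exceptional. By (J2), so is $f$. Enlarge $K$ so that $G\to A$, $f_G$ and $\Pi$ are defined over $K$.

Consider the preimages under $\Pi$ of the preperiodic points in $X(\Kab)$. They are dense in $G$. They are preperiodic for $f_G$ and have
bounded degree over $\Kab$, because $\Pi$ is finite onto its image. Their images in $A$ are preperiodic for a polarized isogeny, hence
torsion. By Lemma \ref{l:cm}, $A$ has complex multiplication. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Statements (1) and (2) are equivalent by Theorem \ref{A}. If there is a subvariety $Z$ as in (3), then (1) fails, by Theorem \ref{B} for
the normalization of $Z$.

Conversely, suppose that the set $S$ of preperiodic points in $X(K'^{\ab})$ is infinite. Since $f(S)\subset S$ and $f$ is finite, $f$ maps
each top-dimensional geometric component of the closure of $S$ onto such a component. So one of them, $Z$, is periodic. The set $S\cap Z$
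is dense in $Z$. After a finite extension of $K'$, its points in the normal locus of $Z$ give a dense set of abelian preperiodic points on
the normalization. By Theorem \ref{B}, (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Take $\pi$ and $g$ from Proposition \ref{p:quot}. The points $\pi(P_i)\in Y(\Kab)$ form a generic small sequence for $\hat h_g$. By Theorem
\ref{B}, $g$ is exceptional with CM.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AD} F. Amoroso and R. Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory 80 (2000), 260--272.
\bibitem{AZ} F. Amoroso and U. Zannier, \emph{A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa (4) 29 (2000), 711--727.
\bibitem{BS} M. Baker and J. H. Silverman, \emph{A lower bound for the canonical height on abelian varieties over abelian extensions}, Math. Res. Lett. 11 (2004), 377--396.
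\bibitem{Be} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.
\bibitem{CL} A. Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich}, J. Reine Angew. Math. 595 (2006), 215--235.
\bibitem{DZ} R. Dvornicich and U. Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. 139 (2007), 527--554.
\bibitem{Fk} N. Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. 18 (2003), 109--122.
\bibitem{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.
\bibitem{FP} A. Ferraguti and C. Pagano, \emph{$K^{\ab}$ has the Bogomolov property for canonical heights}, arXiv:2609.24938.
\bibitem{JSX} Z. Ji, J. Song and J. Xie, \emph{Exceptional maps and abelian points in backward orbits}, arXiv:2609.24701.
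\bibitem{JXZ} Z. Ji, J. Xie and G.-R. Zhang, \emph{Cyclotomic integral points for affine dynamics}, arXiv:2511.13443.
\bibitem{Ku} F.-V. Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. 362 (2010), 5697--5727.
\bibitem{Lo} N. Looper, \emph{A Bogomolov property for the canonical height of maps with superattracting periodic points}, arXiv:2106.13003.
\bibitem{Ra} M. Raynaud, \emph{Sous-vari\'et\'es d'une vari\'et\'e ab\'elienne et points de torsion}, in Arithmetic and geometry I, Birkh\"auser, 1983, 327--352.
\bibitem{Sen} S. Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. 62 (1980), 89--116.
\bibitem{Ta} J. Tate, \emph{$p$-divisible groups}, in Proceedings of a conference on local fields, Springer, 1967, 158--183.
\bibitem{XY} J. Xie and Z. Yang, \emph{Faltings' isogeny theorem via equidistribution}, arXiv:2609.10302.
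\bibitem{Yu} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008), 603--649.
\bibitem{YZ} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. 367 (2017), 1123--1171.
\bibitem{Za} Yu. G. Zarhin, \emph{Endomorphisms and torsion of abelian varieties}, Duke Math. J. 54 (1987), 131--145.
\bibitem{GZ} G.-R. Zhang, \emph{A Bogomolov property for moduli spaces of polynomials over abelian extensions}, arXiv:2610.06382.
\bibitem{Zh} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. 4 (1995), 281--300.
\end{thebibliography}
\end{document}
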